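# The rational stable range for diffeomorphisms of $\#^g(S^n\times S^n)$ has slope two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the rational cohomology of $B\mathrm{Diff}_\partial(W_{g,1}^{2n})$, $2n\ge6$, is stable in degrees below $2g-2$ for $n$ odd and below $2g-3$ for $n$ even, provided $g\ge 7$. Slope two is optimal in every such dimension. For $n$ odd and $g\ge8$, the first unstable class occurs in degree exactly $2g-2$. Previously known ranges had slope less than one. We also double Borel's stable range for $\mathrm{Sp}_{2g}(\mathbb Z)$ and $\mathrm O_{g,g}(\mathbb Z)$, with arbitrary algebraic coefficients.

## 1. Introduction

Fix $n\ge3$. Put $W_{g,1}=D^{2n}\#(S^n\times S^n)^{\#g}$ and $B_g=B\mathrm{Diff}_\partial(W_{g,1})$. Galatius and Randal-Williams [GRW] proved that the spaces $B_g$ satisfy homological stability with slope $1/2$. They identified the stable rational cohomology with a polynomial ring $\mathcal K=\mathbb Q[\kappa_c]$. Here $c$ runs over the monomials of degree greater than $2n$ in $e,p_{\lceil (n+1)/4\rceil},\dots,p_{n-1}$, and $|\kappa_c|=|c|-2n$.

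In which degrees is $\mathcal K$ the cohomology of $B_g$? The best previous results that I know are these.

* For $n$ odd, Sierra [Si] proved rational stability with slope $\frac{3n-6}{3n-5}$. He conjectured that the optimal slope is at least $1$.
* Krannich [Kr], building on Berglund–Madsen [BM], obtained slope $1$ for block diffeomorphisms. For diffeomorphisms his result applies only in degrees bounded in terms of $n$.

Set
$$N=N_g=\begin{cases}2g-2,&n\text{ odd},\\ 2g-3,&n\text{ even}.\end{cases}$$

**Theorem A.** *Let $n\ge3$ and $g\ge7$.*

1. *The maps $H^d(B_{g+1};\mathbb Q)\to H^d(B_g;\mathbb Q)$ and $\mathcal K^d\to H^d(B_g;\mathbb Q)$ are isomorphisms for $d<N$ and injective for $d=N$.*
2. *If $n$ is odd and $g\ge8$, neither map is surjective for $d=2g-2$.*
3. *If $n$ is even, the second map is not injective for $d=4\lfloor g/2\rfloor+4$.*

Thus Sierra's conjecture holds, and the optimal slope is $2$ in all even dimensions $2n\geq 6$. For $n$ odd and $g\geq 8$ the range is exact. For $n$ even the additive constant remains undetermined. We prove nothing about torsion.

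The main input concerns arithmetic groups. For $n$ odd, let $\mathbf G_g=\mathrm{Sp}_{2g}$ and $R=\mathbb Q[c_1,c_3,\dots]$, generated by Chern classes of the Hodge bundle. For $n$ even, let $\mathbf G_g=\mathrm O_{g,g}$ and $R=\mathbb Q[p_1,p_2,\dots]$, generated by Pontryagin classes of a maximal positive subbundle of the standard flat bundle.

**Theorem B.** *Let $g\ge7$. Let $\Gamma$ be a subgroup of $\mathrm{Sp}_{2g}(\mathbb Z)$ containing the principal congruence subgroup of level $2$, or let $\Gamma=\mathrm O_{g,g}(\mathbb Z)$. For every algebraic representation $V$ of $\mathbf G_g$, the map*
$$R^j\otimes V^{\mathbf G_g}\longrightarrow H^j(\Gamma;V)$$
*is an isomorphism for $j<N$ and injective for $j=N$. In the symplectic case it is not surjective for $V=\mathbb Q$, $j=2g-2$ and $g\ge8$.*

The previous ranges were $j<g$ and $j<g-1$ respectively [Bo, Ts, LS]. For the *intersection* cohomology of the Satake compactification of $\mathcal A_g$, the threshold $2g-2$ appears in Taïbi's appendix to [HT]; see also [CPT]. Those results use Arthur's classification, which we do not need.

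**Method.** As in Li–Sun [LS], we combine Franke's theorems with the Vogan–Zuckerman classification. Below degree $N$, the only obstruction is one family of representations whose cohomology starts in degree $g$. We eliminate its contribution by sign arguments on Fourier coefficients (§2).

Theorem A then reduces to stability of the invariant part of the cohomology of Torelli spaces. We analyse their homotopy groups by embedding calculus, following Kupers–Randal-Williams [KRW1]. A formalism for tracking the stabilisation map (§3) preserves the slope two of classical invariant theory throughout this analysis (§4).

## 2. Proof of Theorem B

In this section $G=\mathrm{Sp}_{2g}(\mathbb R)$ or $\mathrm{SO}(g,g)$, with maximal compact subgroup $K=\mathrm U(g)$ or $\mathrm S(\mathrm O(g)\times\mathrm O(g))$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the complexified Cartan decomposition. Until §2.5, $V$ is an irreducible complex algebraic representation of $G$, and in the orthogonal case $\Gamma=\mathrm{SO}_{g,g}(\mathbb Z)$.

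### 2.1. Unitary representations

We use the following results of Vogan–Zuckerman [VZ, Theorems 5.3, 5.5, 5.6].

An irreducible unitary $(\mathfrak g,K^0)$-module having nonzero cohomology with coefficients in $V$ is a module $A_{\mathfrak q}(\lambda)$. Here $\mathfrak q=\mathfrak l+\mathfrak u$ is a $\theta$-stable parabolic subalgebra, and the highest weight $\lambda$ of $V^*$ is a character of $\mathfrak l$. The cohomology begins exactly in degree
$$r(\mathfrak q)=\tfrac12\big(\dim\mathfrak p-\dim(\mathfrak l\cap\mathfrak p)\big).$$
Among irreducible modules with its infinitesimal character, $A_{\mathfrak q}(\lambda)$ is characterised by two properties. It contains the $K^0$-type $\mu=\lambda+2\rho(\mathfrak u\cap\mathfrak p)$. All its $K^0$-types have highest weights
$$\mu+\sum_\beta n_\beta\beta,\qquad n_\beta\in\mathbb Z_{\ge0},\quad \beta\text{ a weight of }\mathfrak u\cap\mathfrak p.\tag{1}$$

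**Lemma 2.1.** *Let $g\ge6$ and $\mathfrak q\neq\mathfrak g$. Either $r(\mathfrak q)\ge N$, or $r(\mathfrak q)=g$ and the Levi subgroup is locally*
$$\mathrm U(1)\times\mathrm{Sp}_{2g-2}(\mathbb R),\qquad \mathrm{SO}(2)\times\mathrm{SO}(g-2,g),\qquad\text{or}\qquad \mathrm{SO}(2)\times\mathrm{SO}(g,g-2).$$

*Proof.* In the symplectic case the Levi subgroup is $\prod\mathrm U(a_i,b_i)\times\mathrm{Sp}_{2g-2s}(\mathbb R)$, where $s=\sum(a_i+b_i)$. Hence $r\ge s(4g+2-3s)/4$.

In the orthogonal case it is $\prod \mathrm U(a_i,b_i)\times\mathrm{SO}(g-2a,g-2b)$, where $a=\sum a_i$ and $b=\sum b_i$. With $s=a+b$, we get $r\ge gs-3ab\ge gs-3s^2/4$.

Both bounds are concave in $s$, equal $N$ at $s=2$, and are at least $N$ at $s=g$. The case $s=1$ gives the listed groups. ∎

Call the modules with $r(\mathfrak q)=g$ *small*. For these, $\lambda=(m,0,\dots,0)$ with $m\ge0$.

### 2.2. Reduction to square-integrable forms

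Let $\mathcal A$ be the space of automorphic forms on $\Gamma\backslash G$ with the generalised infinitesimal character of $V^*$. Its square-integrable part $\mathcal A^2$ is a finite sum of irreducible unitary modules. Franke [F, Theorems 14 and 18] proves the following.

* $H^*(\Gamma;V)=H^*(\mathfrak g,K;\mathcal A\otimes V)$.
* $\mathcal A/\mathcal A^2$ has a finite filtration whose quotients are direct summands of sums of modules $\mathrm{Ind}_P^G(\sigma\otimes e^\nu\otimes\mathrm{Sym}\,\mathfrak a^*_{\mathbb C})$. Here $P=MAU$ is a proper parabolic subgroup, induction is normalised, $\sigma$ is an irreducible unitary representation of $M$, and $\mathrm{Re}\,\nu$ lies in the closed positive chamber.

**Proposition 2.2.** *The map $H^j(\mathfrak g,K;\mathcal A^2\otimes V)\to H^j(\Gamma;V)$ is an isomorphism for $j<N$ and injective for $j=N$.*

*Proof.* Filter the symmetric algebra by degree. It then suffices to show that $\mathrm{Ind}_P^G(\sigma\otimes e^\nu)\otimes V$ has no cohomology below degree $N$.

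Suppose it has cohomology in degree $j$, and let $\lambda_V$ be the highest weight of $V$. By [BW, III.3.3] there is a Kostant representative $w$ such that $x=w(\lambda_V+\rho)$ has the form $x_M-\nu$, with $x_M$ dominant for $M$. Moreover $j\ge\ell(w)+j'$, where $\sigma$ has cohomology in degree $j'$ with coefficients of highest weight $x_M-\rho_M$. The length $\ell(w)$ counts the roots $\alpha$ of $U$ with $\langle x,\alpha\rangle<0$.

Since $\sigma$ is unitary and $M$ is split, the real infinitesimal character of $\sigma$ is invariant under negation. Thus the longest Weyl element $w_M$ of $M$ sends $x_M$ to $-x_M$. For a root $\alpha$ of $U$, it follows that
$$\langle x,\alpha\rangle+\langle x,w_M\alpha\rangle=-2\langle\nu,\alpha\rangle\le0.$$
Neither summand is zero, because $x$ is regular. Since $w_M$ permutes the roots of $U$, we obtain $\ell(w)\ge\frac12\dim U$.

The stabiliser of an isotropic $s$-plane has unipotent radical of dimension $2s(g-s)+s(s\pm1)/2$, with the plus sign in the symplectic case. For $2\le s\le g$ and $g\ge7$, concavity shows that this is at least $2N-1$. So $j\ge N$ unless $P$ is the stabiliser of an isotropic line.

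In that case $\ell(w)\ge g-1$. If $x_M\ne\rho_M$, Lemma 2.1 in rank $g-1$ gives $j'\ge g-1$, so $j\ge 2g-2\ge N$. If $x_M=\rho_M$, then $x$ is $(x_1,g-1,\dots,1)$ or $(x_1,g-2,\dots,0)$, with $x_1\le0$ an integer. Regularity forces $|x_1|$ to exceed the other coordinates. Hence $\ell(w)=\dim U\ge N$. ∎

### 2.3. Small modules: the symplectic case

The next argument is in the spirit of the theory of singular modular forms; compare [Wr].

**Proposition 2.3.** *In the symplectic case, no small module occurs in $\mathcal A^2$.*

*Proof.* After complex conjugation if necessary, the weights of $\mathfrak u\cap\mathfrak p$ are $\varepsilon_1+\varepsilon_i$ for $1\le i\le g$. Put $k=g+m$, so that $\mu=(k+1,1,\dots,1)$. By (1), $\mathfrak p^-$ kills the $K$-type $\mu$, and the $K$-type $\mu+2\varepsilon_2$ is absent.

An occurrence in $\mathcal A^2$ therefore gives a nonzero holomorphic Siegel modular form for $\Gamma$,
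$$F(Z)=\sum_S a_S\,e^{2\pi i\,\mathrm{tr}(SZ)},$$
of weight $\tau=\mathrm{Sym}^k\otimes\det$. The indices $S$ are rational symmetric matrices. Regard $a=a_S$ as a homogeneous polynomial of degree $k$ on $\mathbb C^g$, and put $q(x,y)=x^tSy$ and $q(x)=q(x,x)$. We show that $a=0$.

*Suppose $S$ is singular.* Modularity gives $a(x)=\det(u)\,a(ux)$ for each $u\in\mathrm{GL}_g(\mathbb Z)$ that preserves $q$ and is congruent to $1$ modulo $2$. Choose integral coordinates in which $q$ does not involve $x_g$. The substitution $x_g\mapsto x_g+2x_1$ shows that $a$ does not involve $x_g$. The substitution $x_g\mapsto-x_g$ then gives $a=-a$.

*Suppose $S$ is nonsingular.* The action of $\mathfrak p^+$ corresponds to the Maass–Shimura operator $F\mapsto\tau(Y)^{-1}\partial(\tau(Y)F)$, where $Y=\mathrm{Im}\,Z$. Its component of highest weight $\mu+2\varepsilon_2$ must vanish on $F$. The operator is $\partial F$ plus terms linear in $Y^{-1}$ with holomorphic coefficients. The entries $(Y^{-1})_{ij}$, $i\le j$, are algebraically independent over the holomorphic functions [Sh, §§12–13]. So the same component of $\partial F$ vanishes. Consequently $q\otimes a\in\mathrm{Sym}^2\otimes\mathrm{Sym}^k$ has zero projection to the Schur module $\mathbb S_{(k,2)}$.

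Consider
$$\Omega(x,y)=q(x)\,\partial_y^2a(x)-2(k-1)\,q(x,y)\,\partial_ya(x)+k(k-1)\,q(y)\,a(x),$$
where $\partial_y$ is the derivative in direction $y$. This has bidegree $(k,2)$ and, by Euler's identity, is invariant under $y\mapsto y+tx$. Such polynomials form $\mathbb S_{(k,2)}$, so $\Omega=0$.

If $q(x)=0$, choose $y$ with $q(x,y)=0$ and $q(y)\ne0$. Then $\Omega=0$ gives $a(x)=0$. So the irreducible polynomial $q$ divides $a$. If $a\ne0$, write $a=q^sb$ with $q\nmid b$ and $1\le s\le k/2$. Modulo $q(x)^s$,
$$\Omega\equiv 4s(s-k)\,q(x)^{s-1}q(x,y)^2\,b(x)\not\equiv0.$$
This is a contradiction. ∎

### 2.4. Small modules: the orthogonal case

**Proposition 2.4.** *In the orthogonal case, let $\pi\subset\mathcal A^2$ be irreducible and contain a small $(\mathfrak g,K^0)$-module. Then $H^j(\mathfrak g,K;\pi\otimes V)=0$ for $j<2g-2$.*

*Proof.* Write $\mathbb C^{2g}=A\oplus B$ for the standard representations of the two factors $\mathrm O(g)$, so that $\mathfrak p=A\otimes B$. By symmetry we may assume $\mathfrak u\cap\mathfrak p=z\otimes B$ for an isotropic vector $z\in A$. Let $\chi$ be the nontrivial character of $G/G^0$. On $K$ it equals $\det_A=\det_B$.

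*Step 1: a model.* Let $I$ be the representation on smooth functions on the punctured null cone in $\mathbb R^{g,g}$ that are positively homogeneous of degree $m$. It contains $V$, the harmonic polynomials of degree $m$, and has the same infinitesimal character.

Its $K$-types are the products $\mathcal H^a\boxtimes\mathcal H^b$ of spaces of spherical harmonics. By Howe–Tan [HoT, §2], the action of $\mathfrak p$ has the following transition coefficients, up to nonzero factors.

| From $(a,b)$ to | Coefficient |
|---|---|
| $(a+1,b+1)$ | $m-a-b$ |
| $(a+1,b-1)$ | $m-a+b+g-2$ |
| $(a-1,b+1)$ | $m+a-b+g-2$ |
| $(a-1,b-1)$ | $m+a+b+2g-4$ |

Thus the $K$-finite part of $I$ has a quotient $\Pi$, irreducible under $(\mathfrak g,K^0)$, whose $K$-types are those with $a-b\in g+m+2\mathbb Z_{\ge0}$. By the characterisation (1), $\Pi$ restricts to our small module. Hence $\pi$ is $\Pi$ or $\Pi\otimes\chi$.

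*Step 2: $\Pi\otimes\chi$ does not occur.* Suppose it does. By the Casselman–Wallach theorem [Wal, Ch. 11], we get a nonzero continuous $G$-map $I\otimes\chi\to C^\infty(\Gamma\backslash G)$. Evaluation at the identity gives a nonzero continuous functional $u$ on $I$ with $u(\gamma f)=\chi(\gamma)u(f)$ for $\gamma\in\Gamma$. It is a distribution on the space of null rays.

Let $e\in\mathbb Z^{2g}$ be primitive and isotropic, and put $\Lambda=e^\perp/\mathbb Ze$. The null vectors $v$ with $(v,e)=1$ give a chart, isomorphic to $\Lambda\otimes\mathbb R$, on the space of null rays. These charts cover that space as $e$ varies. The stabiliser of $e$ in $\Gamma$ is $\Lambda\rtimes\mathrm{SO}(\Lambda)$, acting affinely on the chart.

On this chart $u$ is therefore periodic. Its Fourier coefficients satisfy $\hat u(\gamma\xi)=\chi(\gamma)\hat u(\xi)$ for $\xi\in\Lambda$ and $\gamma\in\mathrm{SO}(\Lambda)$.

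The group $\mathrm O(\Lambda)$ is transitive on primitive vectors of each norm [Wa]. So each $\xi$ lies in a hyperbolic plane of $\Lambda$ and is orthogonal to another one. Let $\gamma$ be $-1$ on the second plane and $+1$ on its orthogonal complement. Then $\gamma\xi=\xi$, $\det\gamma=1$ and $\chi(\gamma)=-1$. Hence every $\hat u(\xi)$ vanishes, and $u=0$. This is a contradiction.

*Step 3: $\Pi$ has no cochains below degree $2g-2$.* Suppose $\mathrm{Hom}_K(\Lambda^j\mathfrak p\otimes V,\Pi)\ne0$. Write $A=\langle z,\bar z\rangle\oplus A'$, and consider the circle that rotates the first summand. Its weights on $\Lambda^j\mathfrak p\otimes V$ are at most $g+m$, and the space of weight $g+m$ is
$$\Lambda^g(z\otimes B)\otimes\Lambda^{j-g}(A'\otimes B)\otimes z^m.$$
The only possible common $K$-type is therefore $\mathcal H^{g+m}\boxtimes\mathcal H^0$. Its highest weight vector is fixed by $\mathrm S(\mathrm O(g-2)\times\mathrm O(g))$. So $\Lambda^{j-g}(A'\otimes B)$ contains a nonzero vector on which this group acts by $\det_B$.

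However, an $\mathrm{SO}(d)$-invariant tensor of degree less than $d$ is $\mathrm O(d)$-invariant. Hence $j-g\ge g-2$. ∎

### 2.5. The stable range

By Lemma 2.1 and Propositions 2.3 and 2.4, only the constant functions contribute to $H^j(\mathfrak g,K;\mathcal A^2\otimes V)$ for $j<N$. They form a direct summand of $\mathcal A^2$ when $V$ is trivial, and then contribute $(\Lambda^j\mathfrak p^*)^K$. They do not contribute otherwise.

For $j\le N$, Chern–Weil theory identifies $(\Lambda^j\mathfrak p^*)^K$ with $R^j\otimes\mathbb C$. In the symplectic case this is the usual computation for the Lagrangian Grassmannian. In the orthogonal case, write $\Lambda^j(A\otimes B)=\bigoplus_{|\eta|=j}\mathbb S_\eta A\otimes\mathbb S_{\eta'}B$. The character $\det_A\det_B$ can occur only if $\eta$ has $g$ rows and $g$ columns, which requires $j\ge2g-1$. So for $j\le N$ the $K$-invariants are the $\mathrm O(g)\times\mathrm O(g)$-invariants. These give the cohomology of the Grassmannian of $g$-planes in $\mathbb R^{2g}$, which is $R\otimes\mathbb C$ in this range.

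Proposition 2.2 now proves the first assertion of Theorem B in the symplectic case, and its analogue for $\mathrm{SO}_{g,g}(\mathbb Z)$. Taking invariants under $\mathrm O_{g,g}(\mathbb Z)/\mathrm{SO}_{g,g}(\mathbb Z)$ gives the orthogonal case.

### 2.6. An unstable class in degree $2g-2$

By transfer we may take $\Gamma=\mathrm{Sp}_{2g}(\mathbb Z)$. By the injectivity in Proposition 2.2, it suffices to find a nontrivial irreducible module in $\mathcal A^2$ with cohomology in degree $2g-2$.

For $g\ge8$ there is a cuspidal eigenform $f$ of weight $2g$ for $\mathrm{SL}_2(\mathbb Z)$. Let $\tau$ be the associated unitary automorphic representation of $\mathrm{GL}_2$. Form the Eisenstein series $E(s)$ induced from $\tau|\det|^s\boxtimes1$ on the Levi subgroup $\mathrm{GL}_2\times\mathrm{Sp}_{2g-4}$, using sections that are spherical at all primes.

By the Gindikin–Karpelevich formula, the long intertwining operator is the archimedean operator multiplied by
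$$\frac{L(s-g+2,\tau)\,\zeta(2s)}{L(s+g-1,\tau)\,\zeta(2s+1)}.$$
At $s=\frac12$ the quotient of $L$-values is $L(f,2)/L(f,2g-1)$ in the classical normalisation. This is nonzero, by the functional equation and the Euler product. An unnormalised local intertwining operator never vanishes identically at a point. So $E(s)$ has a pole at $s=\frac12$.

By the constant term formula [MW, II.1.7], the cuspidal exponents of $E(s)$ arise by inserting the block $(s,s)$ or $(-s,-s)$ into $(-(g-2),\dots,-1)$. The terms with $(s,s)$ involve only $\mathrm{GL}_3$ intertwining operators for $\tau|\det|^s\times|\cdot|^{-i}$, with $i\ge1$. Each is $L(s+i,\tau)/L(s+i+1,\tau)$ times a convergent archimedean integral, and so is holomorphic at $\frac12$.

Hence all cuspidal exponents of the leading Laurent coefficient have only negative coordinates. By Langlands' criterion [MW, I.4.11], that coefficient is square-integrable. Thus $\mathcal A^2$ contains an irreducible quotient $J$ of $\mathrm{Ind}(\tau_\infty|\det|^{1/2}\boxtimes1)$. Its infinitesimal character is $(g,1-g,g-2,\dots,1)$, that of the trivial representation. Being unitary, $J$ is therefore some $A_{\mathfrak q}(0)$, by Salamanca-Riba [SR].

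To identify $\mathfrak q$, note that $J$ is a quotient of the representation induced from
$$\tau_\infty|\det|^{1/2}\times|\cdot|^{g-2}\times\dots\times|\cdot|.$$
For $1\le i\le g-2$, the representation $\tau_\infty|\det|^{1/2}\times|\cdot|^i$ of $\mathrm{GL}_3(\mathbb R)$ is irreducible, because $i$ lies strictly between $1-g$ and $g$ [Sp]. We may therefore move the first factor to the end. So $J$ is a Langlands quotient with exponent $(g-2,\dots,1,\frac12,\frac12)$.

The Langlands exponent of $A_{\mathfrak q}(0)$ is the half-sum of the positive restricted roots of its Levi subgroup [VZ, Theorem 6.16]. A factor $\mathrm{Sp}_{2h}(\mathbb R)$ contributes $h,\dots,1$, while unitary factors contribute zeros and equal pairs. The Levi subgroup must therefore be $\mathrm U(1,1)\times\mathrm{Sp}_{2g-4}(\mathbb R)$, for which $r(\mathfrak q)=2g-2$. This completes the proof of Theorem B. ∎

## 3. Pairs of representations

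Let $H_g=\mathbb Q^{2g}$ be the standard representation of $\mathbf G_g$, with hyperbolic basis $e_i,f_i$. Let $H_g^{[m]}\subset H_g^{\otimes m}$ be the common kernel of all contractions.

We recall Weyl's construction [GoW, Ch. 10]. For a partition $\lambda$ of $m$, the image $V_\lambda(g)$ of a Young symmetriser on $H_g^{[m]}$ is zero or absolutely irreducible. The nonzero $V_\lambda(g)$ list the irreducible algebraic representations without repetition. We call $|\lambda|$ the *weight* of $V_\lambda(g)$. If $m\le g$, all these $V_\lambda(g)$ are nonzero, and $\langle e_1,\dots,e_m\rangle^{\otimes m}$ generates $H_g^{[m]}$.

The constituents of $H_g^{\otimes m}$ have weight at most $m$. It follows that the restriction of $V_\lambda(g+1)$ to $\mathbf G_g$ is $V_\lambda(g)$ plus constituents of weight less than $|\lambda|$.

Fix $g$. A *pair* is a $\mathbf G_g$-equivariant map $V_g\to V_{g+1}$, where $V_h$ is an algebraic representation of $\mathbf G_h$. Pairs form an abelian category with an exact tensor product. Put $\mathbf H=(H_g\hookrightarrow H_{g+1})$. What follows is a finite-genus substitute for the stable representation theory of [SS].

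A *test* is an exact functor $\Phi$ from pairs to the category of linear maps between $\mathbb Q$-vector spaces. It *inverts* a pair $\mathbf V$ if $\Phi(\mathbf V)$ is an isomorphism.

**Definition.** A pair has *order at most $k$* if it is inverted by every test that inverts $\mathbf H^{\otimes0},\dots,\mathbf H^{\otimes k}$.

Pairs of order at most $k$ are closed under kernels, cokernels, extensions and direct summands.

Orders add under tensor product. Indeed, let $\mathbf V,\mathbf W$ have orders at most $k,l$, and let $\Phi$ invert $\mathbf H^{\otimes i}$ for $i\le k+l$. For $i\le l$ the test $\Phi(-\otimes\mathbf H^{\otimes i})$ inverts $\mathbf V$. Hence the test $\Phi(\mathbf V\otimes-)$ inverts $\mathbf W$.

For $|\lambda|\le g$, a pair induces a map between its $\lambda$-isotypic parts,
$$V_\lambda(g)\otimes E\hookrightarrow V_g\to V_{g+1}\twoheadrightarrow V_\lambda(g+1)\otimes E'.$$
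This is the standard inclusion tensored with a unique map $E\to E'$. Assigning that map to the pair defines a test $\Phi_\lambda$. In particular, $\Phi_\varnothing$ is the induced map on coinvariants.

**Lemma 3.1.** *If $|\lambda|\le g$ and $k+|\lambda|\le2g+1$, then $\Phi_\lambda$ inverts every pair of order at most $k$.*

*Proof.* It suffices to treat $\mathbf H^{\otimes k}$ for each such $k$. Filter it by the common kernels $F_j$ of all $(j+1)$-fold contractions. The $j$-fold contractions give injections of pairs
$$F_j/F_{j-1}\hookrightarrow\bigoplus\mathbf H^{[k-2j]},\tag{2}$$
with one summand for each choice of $j$ disjoint two-element sets of positions. Put $m=|\lambda|$. Only the quotient with $k-2j=m$ matters, and for it $m+j\le g$.

For this $j$ we claim that (2) is surjective in both genera. Choose a summand and a tensor $v\in\langle e_1,\dots,e_m\rangle^{\otimes m}$. Place $e_{m+i},f_{m+i}$ in the $i$th chosen set of positions, and place $v$ in the remaining positions. The resulting tensor lies in $F_j$. It maps to $v$ in the chosen summand and to zero in the others. Such tensors $v$ generate, which proves the claim.

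Finally, $\Phi_\lambda$ inverts $\mathbf H^{[m]}$ by Weyl's construction. ∎

**Lemma 3.2.** *Suppose a pair has order at most $k$, and both its members have all weights at most $l$. If $l\le g$ and $k+l\le2g+1$, the pair has order at most $l$.*

*Proof.* Restriction does not increase weights, so the constituents of weight at least $m$ form a subpair. By Lemma 3.1, each graded piece of this filtration is a sum of standard pairs $V_\lambda(g)\hookrightarrow V_\lambda(g+1)$ with $|\lambda|=m\le l$. Each standard pair is a summand of the kernel of $\mathbf H^{\otimes m}\to\bigoplus\mathbf H^{\otimes(m-2)}$, so has order at most $m$. ∎

## 4. Torelli spaces

### 4.1. Group actions

Identify $H_g$ with $H_n(W_{g,1};\mathbb Q)$. Let $\mathrm{Mod}_g=\pi_1B_g$, let $\Gamma_g$ be its image in $\mathbf G_g(\mathbb Z)$, and let $I_g$ be the kernel. By Kreck [Kre], $\Gamma_g$ is $\mathrm O_{g,g}(\mathbb Z)$, $\mathrm{Sp}_{2g}(\mathbb Z)$, or the theta subgroup. So Theorem B applies to it. Kreck also gives an exact sequence
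$$1\to\Theta_{2n+1}\to I_g\to\mathrm{Hom}\big(H_n(W_{g,1};\mathbb Z),S\pi_n\mathrm{SO}(n)\big)\to1,\tag{3}$$
where $\Theta_{2n+1}$ is finite. The last group is finite when $n$ is even.

Let $\mathcal T_g$ be the covering space of $B_g$ corresponding to $I_g$. It is nilpotent, and its rational cohomology groups are finite-dimensional algebraic representations of $\Gamma_g$ [KRW1, Theorems A and C].

The group $I_g$ may act nontrivially on homotopy groups, so we pass to a subgroup $C_g\subset\mathrm{Mod}_g$. For $n$ even, take $C_g=\mathrm{Mod}_g$. For $n$ odd, choose $\iota_1\in\mathrm{Mod}_1$ lifting $-1$, put $\iota_g=\iota_1^{\natural g}$, and let $C_g$ be the centraliser of $\iota_g$.

In the odd case $\iota_g$ acts by $-1$ on the last group in (3). Therefore $C_g\cap I_g$ is finite, and $I_g$ has finitely many conjugation orbits on the lifts of $-1$. The second fact shows that $C_gI_g$ has finite index in $\mathrm{Mod}_g$.

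In both cases, then, $C_g\to\mathbf G_g(\mathbb Z)$ has finite kernel and Zariski dense image of finite index. Stabilisation carries $C_g$ into $C_{g+1}$. The representations of $C_g$ obtained from algebraic representations of $\mathbf G_g$ are closed under subquotients and extensions, and equivariant maps between them are $\mathbf G_g$-maps [KRW1, §2.1]. The finite kernel does not affect these statements.

We let $C_g$ act on homotopy groups by conjugation, and write
$$\boldsymbol\pi_q=\big(\pi_q(\mathcal T_g)\otimes\mathbb Q\to\pi_q(\mathcal T_{g+1})\otimes\mathbb Q\big).$$
For $q=1$ this means the rationalisation of the last group in (3). The arguments below show in particular that these are pairs. All genera are at least $7$ unless stated otherwise.

**Lemma 4.1.** *Each of $\boldsymbol\pi_1,\boldsymbol\pi_2$ is zero or isomorphic to $\mathbf H$.*

*Proof.* For $\boldsymbol\pi_1$, use (3): the group $S\pi_n\mathrm{SO}(n)$ has rank at most one.

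By Morlet's lemma of disjunction, the map
$$\widetilde{\mathrm{Diff}}_\partial(D^{2n})/\mathrm{Diff}_\partial(D^{2n})\to\widetilde{\mathrm{Diff}}_\partial(W_{g,1})/\mathrm{Diff}_\partial(W_{g,1})$$
is $(2n-4)$-connected [RW, §4]. The source has trivial rational homotopy in degrees $1$ and $2$, by [KRW2, Theorem A] and the finiteness of the groups of homotopy spheres. So $\boldsymbol\pi_2$ may be computed with block diffeomorphisms.

For those, the surgery calculation of Berglund–Madsen [BM] gives $H^n(W_{g,1},\partial W_{g,1};\mathbb Q)\otimes\pi_{n+2}(G/O)$. The identification is by normal invariants, so it respects the action and stabilisation. ∎

### 4.2. Embedding calculus and stabilisation

Let $M_g$ be $W_{g,1}$ with a closed half of its boundary removed. There is a fibre sequence
$$\mathrm{Diff}_\partial(D^{2n})\to\mathrm{Diff}_\partial(W_{g,1})\to\mathrm{Emb}_\partial(M_g,M_g);\tag{4}$$
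see [KRW1, §3]. The fibre has finitely generated homotopy groups [Ku]. It consists of diffeomorphisms supported in a collar of the removed half. Hence conjugation acts trivially on its homotopy groups, and stabilisation is an equivalence on it.

For source and target manifolds of this kind, embedding calculus gives a convergent tower $T_k\mathrm{Emb}_\partial(M,M'')$, since the handle codimension is $n\ge3$ [We, GW, GK]. The stage $T_0$ is contractible. The $k$th layer over an inclusion is a space $\mathrm{Sec}(M;Z_k)$ of sections of a pointed fibration over the unordered configuration space of $k$ points in $M$. The sections are required to be trivial near the fat diagonal and near configurations meeting $\partial M$.

The fibre $Z_1$ is the frame bundle of the target, of which we need only the basepoint component. For $k\ge2$, the fibre $Z_k$ is the total homotopy fibre of the cube $S\mapsto\mathrm{Conf}_S(M'')$, where $S\subset\{1,\dots,k\}$.

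Write $M=M_g$ and $M'=M_{g+1}=Y\cup M$. Here $Y=(\mathbb R^{2n-1}\times[0,1])\#(S^n\times S^n)$ is glued along $\partial M$. Let $Z_k,Z_k'$ be the fibrations for the targets $M,M'$.

**Lemma 4.2.** *Extension by the identity induces a conjugation-equivariant map between the towers for self-embeddings of $M$ and of $M'$. On layers it is the composite*
$$\mathrm{Sec}(M;Z_k)\to\mathrm{Sec}(M;Z_k')\to\mathrm{Sec}(M';Z_k'),$$
*where the first map is induced by inclusion of targets and the second extends a section trivially.*

*Proof.* For open $U\subset M$ containing $\partial M$, put
$$F(U)=\mathrm{Emb}_\partial(U,M),\qquad P_k(U)=T_k\mathrm{Emb}_\partial(Y\cup U,M').$$
The cofunctor $P_k$ is good. It is polynomial of degree at most $k$, because disjoint closed subsets of $U$ avoiding $\partial M$ are also disjoint closed subsets of $Y\cup U$. Extension by the identity gives compatible maps $F\to P_k$. The maps $T_kF\to T_kP_k\xleftarrow{\simeq}P_k$ then give the map of towers.

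On layers we obtain a map from the homogeneous cofunctor $\mathrm{Sec}(U;Z_k)$ to $Q(U)=\mathrm{Sec}(Y\cup U;Z'_k)$. The cofunctor $Q$ has degree at most $k$. So this map lifts canonically to its top homogeneous layer $L_kQ$.

Take $U$ to be a collar together with $k$ disjoint discs. Then $Q(U)$ is a product indexed by the distributions of $k$ points among the components of $Y\cup U$. The total fibre of the cube obtained by omitting discs is the factor with one point in each disc. Hence trivial extension identifies $\mathrm{Sec}(-;Z_k')$ with $L_kQ$.

On these total fibres, our lift is the map $Z_k\to Z_k'$ induced by $M\subset M'$. Weiss's classification recovers a homogeneous cofunctor functorially from the fibration of these total fibres [We, §§8–10]. This identifies the lift. Every step is natural for conjugation. ∎

### 4.3. The layers

Let $X=M/\partial M\simeq\bigvee^{2g}S^n$. Filter a layer by the fibrewise Postnikov tower of $Z_k$. As in [KRW1, §5], its rational homotopy in degree $j$ is built from the groups
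$$A_j^{k,t}=\Big[\widetilde H^{t-j}(X^{\wedge k}/\Delta;\mathbb Q)\otimes\pi_t(Z_k)\Big]^{\mathfrak S_k},\tag{5}$$
where $\Delta$ is the fat diagonal. More precisely, let $\mathcal S_t$ be the section space of the $t$th Postnikov stage. For $j\ge1$ there are exact sequences
$$\pi_{j+1}(\mathcal S_{t-1})_{\mathbb Q}\to A_j^{k,t}\to\pi_j(\mathcal S_t)_{\mathbb Q}\to\pi_j(\mathcal S_{t-1})_{\mathbb Q}\to A_{j-1}^{k,t}.\tag{6}$$
The base has relative homotopy dimension at most $kn$, so $\pi_j(\mathcal S_t)$ is eventually constant in $t$.

The fundamental groups in (6) are abelian. For $k=1$ the section spaces are $n$-fold loop spaces. For $k\ge2$ the fibres are $c$-connected, with $c=(k-1)(2n-2)$. The fibrewise Freudenthal theorem then gives a $(2c+1-kn)$-connected map from $\mathcal S_t$ to a loop space, and $2c+1-kn\ge3$.

By Lemma 4.2, stabilisation acts on the first factor of (5) through the collapse $M'/\partial M'\to M/\partial M$. It acts on the second through inclusion of targets. We examine the factors in turn.

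*The first factor.* Cover $\Delta$ by the diagonals $\{x_a=x_b\}$. Their intersections are spaces $X^{\wedge i}$ with $i<k$. By Poincaré duality, the reduced cohomology of $X^{\wedge i}$ gives the pair $\mathbf H^{\otimes i}$. The Mayer–Vietoris spectral sequence shows that the first factor has order and weights at most $k$. It vanishes if $t-j>kn$.

*The second factor.* For $k\ge2$, the space $Z_k$ is the total fibre of the cube
$$S\longmapsto M\setminus\{x_s:s\in S\}\simeq M\vee\bigvee_S S^{2n-1},\qquad S\subset\{1,\dots,k-1\}.$$
Consider the free graded Lie algebra on $H_g$ in degree $n-1$ and on $k-1$ invariant generators in degree $2n-2$. By the Hilton–Milnor theorem, $\pi_{*+1}(Z_k)_{\mathbb Q}$ is spanned by the words containing each of the latter generators. The words with $m$ letters from $H_g$ form a summand of a sum of copies of $\mathbf H^{\otimes m}$. They occur in degrees
$$t\ge1+m(n-1)+(k-1)(2n-2).$$
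For $k=1$ the same description and bound hold up to an extension, because $Z_1\simeq M\times\mathrm{SO}(2n)$.

Combining the two factors, a nonzero contribution to $A_j^{k,t}$ satisfies
$$j\ge(m-1)(n-1)+(k-1)(n-2).\tag{7}$$
For $j\ge0$ and $n\ge3$, this implies
$$k+m\le j+3,\qquad m\le\lfloor j/2\rfloor+1.\tag{8}$$
For the first inequality, we may assume $k+m\ge2$ and rewrite the right side of (7) as $(k+m-2)(n-2)+m-1$. The second follows from $k\geq1$.

**Proposition 4.3.** *For $q\ge3$, $\boldsymbol\pi_q$ is a pair of order at most $q+3$, with weights at most $q+2$.*

*Proof.* By (8), $A_j^{k,t}$ has order and weights at most $j+3$. For fixed $j$, only finitely many of these groups are nonzero. The sequences (6), the tower and (4) now give algebraicity and the weight bound, since $\pi_q(\mathcal T_g)=\pi_{q-1}\mathrm{Diff}_\partial(W_{g,1})$.

Let $\Phi$ invert $\mathbf H^{\otimes i}$ for $i\le q+3$. Call a graded pair *good* if $\Phi$ gives an isomorphism in degrees $j<q$ and a surjection in degree $q$. In exact sequences
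$$V''_{j+1}\to V'_j\to V_j\to V''_j\to V'_{j-1},$$
goodness of $V'$ and $V''$ implies goodness of $V$, by the five lemma.

The $A_*^{k,t}$ are good. By (6), the layers are good in degrees $j\ge1$. By induction up the tower, the embedding spaces are good in degrees $j\ge2$. The fibre in (4) contributes pairs of order $0$, so the diffeomorphism groups are also good in degrees $j\ge2$. Now take $j=q-1$. ∎

These bounds are too weak to survive tensor products, so we improve them.

**Proposition 4.4.** *For $q\ge3$ and every $h\ge7$, the weights of $\pi_q(B_h)_{\mathbb Q}$ are at most*
$$w(q)=\lfloor(q-1)/2\rfloor+2.$$

*Proof.* Restriction to the new summand gives, by isotopy extension, a fibre sequence
$$\mathrm{Diff}_\partial(W_{h,1})\to\mathrm{Diff}_\partial(W_{h+1,1})\to E_h=\mathrm{Emb}_\partial(M_1,M_{h+1}).$$
It yields a $C_h$-equivariant exact sequence
$$\pi_q(E_h)_{\mathbb Q}\to\pi_q(B_h)_{\mathbb Q}\to\pi_q(B_{h+1})_{\mathbb Q}\to\pi_{q-1}(E_h)_{\mathbb Q}.\tag{9}$$

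Apply the layer calculation to $E_h$. The first factor of (5) is now a trivial representation independent of $h$. By (7) and (8), for $j\ge2$ the group $\pi_j(E_h)_{\mathbb Q}$ has weights at most $\lfloor j/2\rfloor+1$ and dimension $O(h^{\lfloor j/2\rfloor+1})$.

Summing over the genus in (9) gives $\dim\pi_q(B_h)_{\mathbb Q}=O(h^{w(q)})$. On the other hand, $\dim V_\lambda(h)\ge\binom h{|\lambda|}$, and only $|\lambda|\le q+2$ can occur. This proves the proposition for large $h$.

The first term of (9) has weights at most $\lfloor q/2\rfloor+1\le w(q)$. Restriction does not increase weights. Descending induction on $h$ therefore proves the proposition for all $h\geq 7$. ∎

**Corollary 4.5.** *For $1\le q\le g-1$, $\boldsymbol\pi_q$ has order at most $q$.*

*Proof.* For $q\le2$, use Lemma 4.1. Otherwise $w(q)\le q\le g$, and
$$(q+3)+w(q)\le g+3+\lfloor g/2\rfloor\le2g+1.$$
Apply Lemma 3.2. ∎

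### 4.4. Stability of coinvariants

**Theorem 4.6.** *For $g\geq7$, the map*
$$H_d(\mathcal T_g;\mathbb Q)_{\mathbf G_g}\to H_d(\mathcal T_{g+1};\mathbb Q)_{\mathbf G_{g+1}}$$
*is an isomorphism for $d<2g-2$ and surjective for $d=2g-2$.*

*Proof.* The space $\mathcal T_g$ is nilpotent and of finite rational type, and its fundamental group is rationally abelian. Its minimal model is therefore free on the duals of its rational homotopy groups.

Filter the model by word length and dualise. This gives a spectral sequence converging to $H_*(\mathcal T_g;\mathbb Q)$, whose first page is the graded symmetric algebra on $\pi_*(\mathcal T_g)_{\mathbb Q}$. It is natural for based maps. So we obtain a spectral sequence of pairs. Its first page in degree $d$ is a sum of summands of the pairs
$$\boldsymbol\pi_{q_1}\otimes\dots\otimes\boldsymbol\pi_{q_s},\qquad q_1\ge\dots\ge q_s\geq1,\quad\sum q_i=d.$$

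Suppose $d\le2g-2$. Then $q_i\le g-1$ for $i\ge2$. By Proposition 4.3 and Corollary 4.5, the tensor product has order at most $d+3\le2g+1$. By Lemma 3.1, $\Phi_\varnothing$ inverts it.

Applying the exact functor $\Phi_\varnothing$ thus gives a map of spectral sequences that is an isomorphism on the first page in degrees at most $2g-2$. The theorem follows by comparison. ∎

## 5. Proof of Theorem A

**(1)** Consider the Serre spectral sequences
$$E_2^{p,q}(g)=H^p\big(\Gamma_g;H^q(\mathcal T_g;\mathbb Q)\big)\Longrightarrow H^{p+q}(B_g;\mathbb Q).$$
For $p<N$, Theorem B identifies the restriction map $E_2^{p,q}(g+1)\to E_2^{p,q}(g)$ with
$$R^p\otimes H^q(\mathcal T_{g+1};\mathbb Q)^{\mathbf G_{g+1}}\to R^p\otimes H^q(\mathcal T_g;\mathbb Q)^{\mathbf G_g}.$$
For $(p,q)=(N,0)$, it identifies the map with the injection $R^N\to H^N(\Gamma_g;\mathbb Q)$.

By the dual of Theorem 4.6, the map on $E_2$ is an isomorphism in total degrees below $N$ and injective in total degree $N$. These properties pass to every later page and to the abutment. Applying this in all genera $h\ge g$ gives the assertion about $\mathcal K$.

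**(2)** Let $n$ be odd and $g\ge8$. By Theorem B, the map on $E_2^{N,0}$ has nonzero cokernel. No differential leaves this position. The differentials entering it start in total degree $N-1$, where the two spectral sequences are isomorphic on every page. So this cokernel survives to $E_\infty$.

All the maps on $E_\infty$ in total degree $N$ are injective. Hence
$$\dim H^N(B_g;\mathbb Q)>\dim H^N(B_{g+1};\mathbb Q)=\dim\mathcal K^N.$$

**(3)** Let $n$ be even, and let $H^+$ be a maximal positive subbundle of the flat bundle $H_g\otimes\mathbb R$. Its Pontryagin classes are stable. By the family signature theorem [At], the degree $4j$ component of its Pontryagin character is a nonzero multiple of $\kappa_{L_{n/2+j}}$, where $L_i$ is the Hirzebruch polynomial. This class is a linear combination of generators of $\mathcal K$ of degree $4j$.

For $j=1$ the class is nonzero. Indeed, $p_{n/2+1}$ has nonzero coefficient in $L_{n/2+1}$, and $\lceil (n+1)/4\rceil\le n/2+1\le n-1$.

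Modulo the generators of $\mathcal K$ of degree greater than $4$, Newton's identities give $p_j(H^+)\equiv p_1(H^+)^j/j!$. So every $p_j(H^+)$ is nonzero in $\mathcal K$. On $B_g$, however, $H^+$ has rank $g$, so $p_{\lfloor g/2\rfloor+1}(H^+)=0$. ∎
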